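# Irreducible cocompact lattices of higher rank are not automatic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no irreducible cocompact lattice in a semisimple real Lie group of rank at least two is automatic. Consequently, CAT(0) groups need not be automatic, and automaticity is not a quasi-isometry invariant.

## 1. Introduction

A finitely generated group is *automatic* if it has a regular language of normal forms such that normal forms of adjacent elements synchronously fellow-travel [E+]. It is *biautomatic* if the starting points may also be adjacent.

Two long-standing problems ask how this notion relates to nonpositive curvature.

1. Is every CAT(0) group automatic? See [FHT] and [Re, §6].
2. Are cocompact higher-rank lattices automatic, or biautomatic? See the discussion of McCammond's Problem 34 in [HV]. A 2021 ICERM problem session asked for a single example either way [IC].

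The best previous results known to me are these.

- Cocompact lattices of rank one are biautomatic [E+]. So are groups acting geometrically on Euclidean buildings (Świątkowski [Sw]).
- The groups $\mathrm{SL}_n(\mathbb Z)$, $n\ge3$, are not automatic (Epstein–Thurston [E+]). The obstruction is an exponential filling function. It applies to all irreducible *non-cocompact* higher-rank lattices [LY], but to no CAT(0) group.
- Leary–Minasyan [LM] and Hughes–Valiunas [HV] constructed CAT(0) groups that are not *bi*automatic. These are HNN extensions acting on products with a tree factor. Neither paper decides whether they are automatic.

We answer both questions.

**Theorem.** *Let $G$ be a connected semisimple real Lie group with finite centre, no compact factors, and real rank at least $2$. Then no irreducible cocompact lattice $\Gamma<G$ is automatic.*

This includes all cocompact lattices in $\mathrm{SL}_n(\mathbb R)$ for $n\ge3$. To my knowledge, even non-biautomaticity was not known for any group covered by the Theorem.

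**Corollary.**

1. *There is a closed nonpositively curved $4$-manifold whose fundamental group is not automatic. This group is linear, CAT(0) and hierarchically hyperbolic.*
2. *Automaticity is not a quasi-isometry invariant.*
3. *A cocompact lattice in a connected centre-free semisimple Lie group without compact factors is virtually biautomatic if and only if it is virtually a product of rank-one lattices.*

*Proof.* For (1) and (2), take a torsion-free irreducible cocompact lattice in $\mathrm{PSL}_2(\mathbb R)^2$. It is hierarchically hyperbolic [Hu]. It is quasi-isometric to a product of two surface groups, which is biautomatic.

For (3), the lattice is virtually a product of irreducible lattices. Each factor is the centralizer of the others, so it inherits biautomaticity [GS]. Conversely, products of hyperbolic groups are biautomatic. ∎

### The method

One step of the proof parallels Hagen's obstruction to cocompactly cubulating crystallographic groups [Ha]. There, a finite combinatorial structure singles out finitely many directions in a flat. Translations fix these directions because parallel rays fellow-travel, and the point group permutes them. The obstruction is that the geometry may admit no such configuration. For automatic structures on abelian groups, finite sets of directions go back to Neumann–Shapiro [NS] and are used in [LM].

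We work in a *random* maximal flat, with the Weyl group $W$ in place of the point group. An automatic structure singles out one finite orbit $Wv$ of velocities (§4). By a theorem of Benoist, some loop of the automaton travels in a direction other than $v$.

We then build a flat containing two approximate combing lines (§§5–6). One keeps the velocity $v$. The other is steered towards it by repeated use of the special loop. They start far apart and end comparatively close, which contradicts fellow-travelling. The use of mixing transverse to the lines is inspired by Katok–Spatzier [KSp].

## 2. Geometric preliminaries

Suppose throughout that $\Gamma$ is automatic. Automaticity passes to finite-index subgroups [E+], and to quotients by finite normal subgroups (use the same language). By Margulis's arithmeticity theorem [Ma], we may therefore assume the following. There is a $\mathbb Q$-simple adjoint group $\mathbf G$ with $\mathbf G(\mathbb R)^\circ=G\times G_c$ and $G_c$ compact, and $\Gamma$ is the isomorphic projection of a torsion-free arithmetic subgroup of $\mathbf G(\mathbb Q)$.

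Let $X=G/K$, with base point $o$. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$, and let $\mathfrak a\subset\mathfrak p$ be a Cartan subspace, of dimension $r\ge2$. We write:

- $\mathfrak a^+$ for the closed positive chamber, and $2\rho$ for the sum of the positive roots with multiplicity;
- $\mu:G\to\mathfrak a^+$ for the Cartan projection;
- $M=Z_K(\mathfrak a)$, $P=MAN^+$ and $U=N^-$;
- $\mathcal O_R=\{x\in G:d(xo,o)\le R\}$ and $Y=\Gamma\backslash G$.

Each $x\in G$ gives an isometrically parametrized flat
$$F_x:\mathfrak a\to X,\qquad F_x(a)=xe^ao .$$
All Haar measures are written $\operatorname{vol}$, and $\operatorname{vol}Y=1$. The letters $c,C$ denote positive constants that may change from line to line. We use three standard facts.

**(G1)** We have $|\mu(g_1gg_2)-\mu(g)|\le d(o,g_1o)+d(o,g_2o)$. The function $\chi\circ\mu$ is subadditive for every dominant weight $\chi$. Also $2\rho(\mu(g^{-1}))=2\rho(\mu(g))$.

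**(G2)** In Cartan coordinates, Haar measure has density at most $Ce^{2\rho(a)}$.

**(G3)** The set $UP\cong U\times P$ is Zariski open in $G$, and Haar measure is a product measure on it. Uniformly in $a\in\mathfrak a^+$, the maps $u\mapsto e^aue^{-a}$ on $U$ and $p\mapsto e^{-a}pe^a$ on $P$ send bounded sets to bounded sets. The first multiplies volume by $e^{-2\rho(a)}$.

**Lemma 1.** *For every $R$ there is $C_R$ such that, for all $g\in G$,*
$$\operatorname{vol}\{x\in\mathcal O_R:d(go,F_x(\mathfrak a))\le R\}\le C_R\,e^{-2\rho(\mu(g))}.$$

*Proof.* Put $b=\mu(g)$. By (G1), each such $x$ satisfies $d(go,F_x(\sigma b))\le3R$ for some $\sigma\in W$. By right $K$-invariance it suffices to treat $\sigma=1$. Any two such $x,x'$ then satisfy $x^{-1}x'\in Q\cap e^bQe^{-b}$, where $Q=\mathcal O_{6R}$.

Let $V=V_UV_P\subset UP$ be a compact identity neighbourhood. Cover $Q$ by finitely many sets $Q_i$ with $Q_i^{-1}Q_i\subset V$. Each $Q_i\cap e^bQ_je^{-b}$ lies in a translate of $V\cap e^bVe^{-b}\subset(e^bV_Ue^{-b})V_P$. Now apply (G3). ∎

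**Lemma 2.** *Given $L,D,b>0$, there are $R,b'>0$ with the following property. Let $m\ge1$ and $x\in G$. Let $f:X\to X$ be $L$-Lipschitz and move each point at most $Lm$. If a measurable set $B\subset\mathfrak a$ has diameter at most $Dm$ and volume at least $bm^r$, then*
$$B^+=\{z\in\mathfrak a:d(fF_x(z),F_x(B))<R\}$$
*has volume at least $b'm^r$.*

*Proof.* Let $\pi:X\to\mathfrak a$ be nearest-point projection to the flat $F_x$. We claim that its $r$-dimensional Jacobian at distance $t$ from the flat is at most $C/t$.

Use normal coordinates $(a,Z)\mapsto xe^a\exp(Z)o$, with $Z\in\mathfrak a^\perp\subset\mathfrak p$. Let $J$ be the nonnegative square root of $(\operatorname{ad}Z)^2|_{\mathfrak p}$. By the Jacobi equation, the differential of these coordinates is, after parallel transport,
$$(a',Z')\longmapsto(\cosh J)a'+\tfrac{\sinh J}{J}Z'.$$
Hence
$$d\pi=Q^{-1}\circ\operatorname{pr}_{\mathfrak a}\circ\tfrac{J}{\sinh J},\qquad Q=\operatorname{pr}_{\mathfrak a}\circ(J\coth J)|_{\mathfrak a}.$$
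As symmetric operators, $Q\ge I$ and $Q\ge\operatorname{pr}_{\mathfrak a}J|_{\mathfrak a}$. The trace of the last operator is continuous and homogeneous of degree one in $Z$. It is positive for $Z\ne0$, because $[Z,\mathfrak a]\ne0$. So $\det Q\ge c|Z|$, which proves the claim.

The map $h=\pi fF_x:\mathfrak a\to\mathfrak a$ is $L$-Lipschitz and moves points at most $Lm$. It is therefore onto. On $h^{-1}(B)\setminus B^+$ its Jacobian is at most $CL^r/R$. The area formula gives
$$bm^r\le L^r\operatorname{vol}B^++CL^rR^{-1}(D+L)^rm^r.$$
Take $R$ large. ∎

## 3. A combing based at infinity

Choose an automatic structure in which each element has a unique normal form [E+, Theorem 2.5.1]. Choose a deterministic automaton for it in which every state lies on an accepting path. For a path $w$ in the automaton, let $|w|$ be its length and $\bar w\in\Gamma$ its value. By uniqueness, distinct paths with the same initial and terminal states have distinct values.

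**Lemma 3.** *There are a strongly connected component $\mathcal C$ of the automaton, a state $s\in\mathcal C$, a constant $L\ge1$, and maps $\Phi_m:X\to X$ for integers $m\ge1$, with the following properties.*

- **(F1)** *$\Phi_m$ is $L$-Lipschitz and moves points at most $Lm$.*
- **(F2)** *$d(\Phi_m\Phi_{m'}y,\Phi_{m+m'}y)\le L$ for all $y,m,m'$.*
- **(F3)** *For all $y,m$ there are $\gamma\in\Gamma$ and a path $w$ in $\mathcal C$ of length $m$ with $d(\gamma o,\Phi_my)\le L$ and $d(\gamma\bar wo,y)\le L$.*
- **(F4)** *For every $y$ there is $\gamma\in\Gamma$ with $d(\gamma o,y)\le L$ such that $d(\Phi_{|w|}(\gamma\bar wo),y)\le L$ for every nonempty loop $w$ at $s$.*

Informally, $\Phi_m$ moves each point $m$ steps backwards along its combing line.

*Proof.* A *run* is a path from the start state. Let $u[t]\in\Gamma$ be the value of the run $u$ with its last $t$ edges deleted. Every run extends to an accepted word in boundedly many steps. Normal forms of adjacent elements fellow-travel and have boundedly different lengths [E+, Lemma 2.3.9]. So, in a word metric,
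$$d(u[t],u'[t])\le C\,(d(\bar u,\bar u')+1)\qquad(0\le t\le|u|,|u'|).\tag{1}$$

Say that a state *occurs at* $\gamma$ if some run with value $\gamma$ ends in that state. Let $Q$ be a minimal set of states such that $\Gamma$ contains arbitrarily large balls in which only states of $Q$ occur. Then $Q\ne\emptyset$.

Choose $s\in Q$ so that every state of $Q$ from which $s$ is reachable lies in the strongly connected component $\mathcal C$ of $s$. By minimality there is $R_0$ such that $s$ occurs in every $R_0$-ball in which only states of $Q$ occur.

Choose balls $B(\gamma_j,j)$ that avoid the identity and in which only states of $Q$ occur. For $\gamma\in\Gamma$ and large $j$, choose a run $u_{j,\gamma}$ ending in state $s$, with value within $R_0$ of $\gamma_j\gamma$. Pass to a diagonal subsequence so that, for all $\gamma$ and $m$, the last $m$ edges of $u_{j,\gamma}$ and the element
$$\varphi_m(\gamma)=\gamma_j^{-1}u_{j,\gamma}[m]$$
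are eventually independent of $j$. The states along those edges lie in $Q$ and lead to $s$, so they lie in $\mathcal C$.

The maps $\varphi_m$ satisfy the analogues of (F1)–(F4) on $\Gamma$:

- (F1) follows from (1), and (F3) holds by construction.
- For (F2), apply (1) to the run $u_{j,\varphi_{m'}(\gamma)}$ and the run $u_{j,\gamma}$ with its last $m'$ edges deleted.
- For (F4) at $\gamma'$, put $\gamma=\varphi_0(\gamma')$ and apply (1) to the runs $u_{j,\gamma'}w$ and $u_{j,\gamma\bar w}$.

Finally, let $(\chi_\gamma)$ be a Lipschitz partition of unity on $X$ formed by the $\Gamma$-translates of one compactly supported function. Define $\Phi_m(y)$ to be the barycentre of the points $\varphi_m(\gamma)o$ with weights $\chi_\gamma(y)$. Barycentres in CAT(0) spaces are $1$-Lipschitz for the Wasserstein distance. So the maps $\Phi_m$ are uniformly Lipschitz and uniformly close to $\varphi_m$ on $\Gamma o$. ∎

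## 4. The typical velocity

From now on, a *path* is a path in $\mathcal C$, and a *loop* is a path from $s$ to $s$, possibly empty. Let $S\subset\Gamma$ be the semigroup of values of loops. Define weights
$$q(w)=e^{-2\rho(\mu(\bar w))},\qquad q(\mathcal W)=\sum_{w\in\mathcal W}q(w).$$
By (G1), $q(ww')\ge q(w)q(w')$.

Any path can be *closed up* to a loop by adding boundedly many edges at each end. This operation is boundedly-many-to-one and changes $\mu(\bar w)$ by a bounded amount.

For a set $\mathcal W$ of paths, let $\mathcal S_R(\mathcal W)\subset Y$ be the set of $\Gamma x$ for which there are $\gamma\in\Gamma$ and $w\in\mathcal W$ with
$$d(\gamma\bar wo,xo)\le R\quad\text{and}\quad d(\gamma o,F_x(\mathfrak a))\le R .$$
Lemma 1, applied to $g=\bar w^{-1}$, gives
$$\operatorname{vol}\mathcal S_R(\mathcal W)\le C_R\,q(\mathcal W).\tag{2}$$

**Lemma 4.** *The set $\mathcal P_m$ of all paths of length $m$ satisfies $c\le q(\mathcal P_m)\le C$, uniformly in $m$.*

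*Proof.* Let $Z_m$ be the total weight of the loops of length $m\ge1$. Their values are distinct and move $o$ at most $Cm$. So $Z_m\le Cm^r$, by (G2) and discreteness of $\Gamma$. Since $Z_m^j\le Z_{jm}\le C(jm)^r$ for all $j$, we get $Z_m\le1$. Closing up gives the upper bound.

For the lower bound, apply Lemma 2 to $f=\Phi_m$ and the ball $B$ of radius $m$ about $0$. By (F3), each $z\in B^+$ satisfies $\Gamma xe^z\in\mathcal S_{R+L}(\mathcal P_m)$. So, for every $x$, this holds for a definite proportion of the $z$ with $|z|\le(L+1)m+R$. Integrating over $\Gamma x\in Y$ gives $\operatorname{vol}\mathcal S_{R+L}(\mathcal P_m)\ge c$. Now use (2). ∎

**Lemma 5.** *$S$ is Zariski dense in $G$.*

*Proof.* Lift $S$ to $\mathbf G(\mathbb Q)$ and let $\mathbf H$ be its Zariski closure, which is a $\mathbb Q$-subgroup. By cocompactness and Godement's criterion, $\mathbf G(\mathbb Q)$ has no nontrivial unipotent elements. Hence $\mathbf H$ is reductive.

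Extend $\mu$ trivially on $G_c$. Lemma 4 gives $\sum_{g\in S}e^{-2\rho(\mu(g))}=\infty$. By discreteness, $\int_He^{-2\rho(\mu(h))}\,dh=\infty$, where $H=\mathbf H(\mathbb R)^\circ$.

By Mostow's theorem, a conjugate $\mathfrak h$ of $\operatorname{Lie}H$ is stable under the Cartan involution and has a Cartan subspace $\mathfrak b\subset\mathfrak a$. For $b\in\mathfrak b$, let $\Delta(b)\ge0$ be the sum of the positive eigenvalues of $\operatorname{ad}b$ on $\operatorname{Lie}\mathbf G(\mathbb R)/\mathfrak h$. The analogue of (G2) for $H$ gives $\int_{\mathfrak b}e^{-\Delta(b)}db=\infty$. By homogeneity, $\Delta(b)=0$ for some $b\neq0$.

Thus $\mathfrak h$ contains all positive eigenspaces of $\operatorname{ad}b$. By the Cartan involution it also contains the negative ones. These eigenspaces generate a nonzero ideal.

The largest ideal of $\operatorname{Lie}\mathbf G$ contained in $\operatorname{Lie}\mathbf H$ is therefore nonzero, and it is defined over $\mathbb Q$. Since $\mathbf G$ is $\mathbb Q$-simple, $\mathbf H=\mathbf G$. ∎

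The next proof uses two classical results.

**Ledrappier's theorem** [Le, Theorem 1]. Consider a measurable linear cocycle over a two-sided shift with an invariant probability measure. Suppose that its generator is bounded with bounded inverse and depends only on the coordinates $\ge0$, and that all its Lyapunov exponents coincide. Then every measurable equivariant family of probability measures on projective space depends, almost surely, only on the coordinates $\ge0$.

**Furstenberg's lemma** [Zi, §3.2]. The stabilizer in $\mathrm{GL}(E)$ of a probability measure on $\mathbb P(E)$ either consists of similarities of some Euclidean norm, or preserves a finite nonempty union of nonzero proper subspaces.

**Proposition 6.** *There is a vector $v$ in the interior of $\mathfrak a^+$ such that, for every $\varepsilon>0$,*
$$q\{w\in\mathcal P_m:|\mu(\bar w)-mv|>\varepsilon m\}\longrightarrow0\qquad(m\to\infty).$$

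*Proof.* **Step 1: a stationary measure.** Let $[w,j]$ denote the path $w$ with the origin placed after its $j$-th edge, padded with blanks on both sides. Put
$$\nu_N=\frac1{N^2}\sum_{|w|\le3N}\ \sum_{j=0}^{|w|}q(w)\,\delta_{[w,j]},\qquad \nu_N^\pm=\frac1N\sum_{\text{loops }u,\ |u|\le N}q(u)\,\delta_u .$$
In $\nu_N^-$ the loop ends at the origin, and in $\nu_N^+$ it starts there.

By Lemma 4, all three total masses are bounded above and below. Take weak limits $\nu,\nu^-,\nu^+$ along a common subsequence. The mass of the configurations with an endpoint at a given distance from the origin tends to zero. So $\nu$ is a shift-invariant measure on bi-infinite paths, and $\nu^\pm$ are nonzero measures on one-sided infinite paths.

The inequality $q(uwu')\ge q(u)q(w)q(u')$ gives, for every loop $w$,
$$\nu\ \ge\ q(w)\cdot\nu^-\otimes\delta_w\otimes\nu^+.\tag{3}$$
Here the product measure is the distribution of $\xi^-w\xi^+$, with the origin just before $w$.

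**Step 2: the law of large numbers.** Apply Kingman's theorem to $\chi\circ\mu$ for the fundamental weights $\chi$. It shows that the limits
$$\lim_m\tfrac1m\mu(\bar\xi_{-m}\cdots\bar\xi_{-1})\quad\text{and}\quad\lim_m\tfrac1m\mu(\bar\xi_0\cdots\bar\xi_{m-1})$$
exist and agree for $\nu$-almost every $\xi$. By (3) with $w$ empty, they agree $(\nu^-\otimes\nu^+)$-almost everywhere. One depends only on $\xi^-$ and the other only on $\xi^+$. So both equal a constant $v\in\mathfrak a^+$ almost everywhere for the product measure.

Restrict $\nu$ to the invariant set on which the limits equal $v$. Then (3) remains true. It gives $q(w)\le C\nu\{\xi:\xi_0\cdots\xi_{m-1}=w\}$ for each loop $w$ of length $m$. This proves the stated convergence for loops. Closing up proves it for paths.

**Step 3: regularity.** We combine Ledrappier's theorem with the product structure (3), in the spirit of [BGV].

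Suppose that $\alpha(v)=0$ for a simple root $\alpha$. There is an irreducible algebraic representation $\tau$ of $G$ on a Euclidean space $V$ whose highest restricted weight space is a line, and for which the ratio of the two largest singular values of $\tau(g)$ is $e^{\alpha(\mu(g))}$ (Tits; see [BQ, Ch. 6]). Let $G$ act on row vectors, and consider the cocycle $\tau(\bar\xi_0\cdots\bar\xi_{m-1})$.

Oseledets' theorem gives $V=E\oplus E'$, where $E$ is the top Lyapunov space and $E'$ is the sum of the others. We have $\dim E\ge2$, because $\alpha(v)=0$. The space $E$ depends only on the past $\xi_{<0}$, and $E'$ only on the future $\xi_{\ge0}$.

By averaging, choose an equivariant family $\theta$ of probability measures on $\mathbb P(E)$. Let $\theta'$ be its image on $\mathbb P(V/E')$. The cocycles on $E$ and on $V/E'$ each have a single exponent. By Ledrappier's theorem, $\theta'$ depends only on the future. By the same theorem with time reversed, $\theta$ depends only on the past.

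There are countably many loops. So (3) lets us fix $\xi^-,\xi^+$ such that all these almost-sure statements hold along the shift orbit of $\xi^-w\xi^+$, for every loop $w$. Now $\xi^-$ determines $(E,\theta)$, and $\xi^+$ determines $(E',\theta')$. For every $g\in S$, the map
$$\Theta(g):E\to V/E',\qquad y\mapsto y\tau(g)+E',$$
is an isomorphism sending $\theta$ to $\theta'$. Identify $V/E'$ with $E$ through $\Theta(1)$, and apply Furstenberg's lemma.

*First case: every $\Theta(g)$ with $g\in S$ is a similarity.* Being a similarity or zero is a polynomial condition. By Lemma 5 it holds for all $g\in G$, and hence for all limits of scalar multiples of the maps $\Theta(g)$.

But for $a$ in the interior of $\mathfrak a^+$, suitable multiples of $\tau(g_1e^{ta}g_2)$ converge to a rank-one operator as $t\to\infty$. By irreducibility, we can choose $g_1,g_2$ so that its kernel does not contain $E$ and its image is not contained in $E'$. The induced map $E\to V/E'$ has rank one. This contradicts $\dim E\ge2$.

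*Second case: for some $y\ne0$, the set $y\Theta(S)$ lies in a finite union of proper subspaces.* By Lemma 5 and connectedness of $G$, the set $y\Theta(G)$ lies in one of them. So $y\tau(G)$ does not span $V$, which contradicts irreducibility. ∎

## 5. Combing lines in flats

By Proposition 6 and (2), we can choose $\varepsilon_m\to0$ and $R_m\to\infty$ so slowly that $\varepsilon_mm\to\infty$, $R_m\le m/2$, and
$$\operatorname{vol}\mathcal S_{R_m+1}(\mathcal W_m)\to0,\quad\text{where }\ \mathcal W_m=\{w\in\mathcal P_m:|\mu(\bar w)-mv|>\varepsilon_mm\}.$$
Put $\mathcal B_m=\mathcal S_{R_m}(\mathcal W_m)$. By (F3) and (G1), the following holds for each fixed $R$ and all large $m$.

> **(∗)** If $\Gamma xe^z\notin\mathcal B_m$ and $d(\Phi_mF_x(z),F_x(z'))\le R$, then $|z-z'-m\sigma v|\le2\varepsilon_mm$ for some $\sigma\in W$.

Thus $Wv$ is the finite set of directions mentioned in the introduction.

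**Lemma 7 (typical segments).**

*(a) For each $\eta\in(0,1]$ there are $R,b>0$ such that the following holds for all large $m$ and all $x_0\in G$. For a proportion at least $1/(2|W|)$ of the $x\in x_0\mathcal O_1$, there is a set of $z\in\mathfrak a$ of volume at least $bm^r$, each admitting a $z'$ with*
$$|z'|\le\eta m,\qquad|z-z'-mv|\le2\varepsilon_mm,\qquad d(\Phi_mF_x(z),F_x(z'))\le R.$$

*(b) There are a compact set $U_0\subset U$ and $c>0$ such that, for each $\eta>0$, all large $m$ and all $x_0\in G$,*
$$\operatorname{vol}\{u\in U_0:d(\Phi_mF_{x_0u}(mv),F_{x_0u}(0))\le\eta m\}\ge c .$$

*Proof.* (a) Apply Lemma 2 to $\Phi_m$ and the ball $B$ of radius $\eta m$ about $0$. For every $x$, the set $B^+$ has volume at least $b'm^r$. For large $m$ it lies in the ball of radius $(L+2)m$.

The projection $x_0\mathcal O_1\to Y$ has uniformly bounded multiplicity, and $\operatorname{vol}\mathcal B_m\to0$. By Fubini's theorem and Markov's inequality, for all but a proportion $o(1)$ of the $x$, at least half of the $z\in B^+$ satisfy $\Gamma xe^z\notin\mathcal B_m$.

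By (∗), each such $x$ satisfies the conclusion with $b=b'/(2|W|)$ and with some $\sigma v$ in place of $v$. Right multiplication by representatives of $W$ in $K$ preserves $x_0\mathcal O_1$ and permutes these alternatives transitively. This proves (a).

(b) For $x$ as in (a), property (F1) gives
$$d(\Phi_mF_x(mv),F_x(0))\le(L+1)\eta m+o(m).$$
Outside a proportion $1/(4|W|)$ of $x_0\mathcal O_1$, we can write $x=x_0up$ with $u,p$ in fixed compact subsets of $U,P$. By (G3), replacing $x$ by $x_0u$ moves $F_x(0)$ and $F_x(mv)$ a bounded distance. Apply Fubini's theorem and rename $\eta$. ∎

**Benoist's theorem** ([Be]; see also [BQ]) states that the Jordan projections of the loxodromic elements of a Zariski dense subsemigroup of $G$ generate a closed cone with nonempty interior in $\mathfrak a$. Since $r\ge2$, Lemma 5 gives a loop $w_*$, of length $\ell$ say, whose value is
$$g=h\,m_0e^\lambda h^{-1},\qquad h\in G,\quad m_0\in M,\quad\lambda\in\mathfrak a^+\setminus\mathbb Rv.$$
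Fix this loop and put $\beta_n=e^{-2\rho(\lambda)n}$. By (G1), $q(w_*^n)\le C\beta_n$.

**Lemma 8 (special segments).** *There are a compact set $U_0\subset U$ and constants $c,R>0$ such that the following holds for all $n\ge1$ and $x_0\in G$. For a set of $u\in U_0$ of volume at least $c\beta_n$, the element $x=x_0u$ satisfies*
$$d(\Phi_{\ell n}F_x(n\lambda),F_x(0))\le R,$$
*and there is $\gamma'\in\Gamma$ with $d(\gamma'o,F_x(0))\le R$ and $d(\gamma'g^no,F_x(n\lambda))\le R$.*

*Proof.* Take $\gamma$ from (F4) at the point $x_0o$, so that $x_0^{-1}\gamma\in\mathcal O_L$. By Lemma 5, for each $y\in\mathcal O_L$ some loop $w$ satisfies $y\bar wh\in UP$. By compactness of $\mathcal O_L$, we can choose $w$ from a fixed finite set so that $x_0^{-1}\gamma\bar wh=u_0p$, with $u_0,p$ in fixed compact subsets of $U,P$.

Put $\gamma'=\gamma\bar w$. Then
$$\gamma'g^no=x_0u_0e^{n\lambda}\,(e^{-n\lambda}pe^{n\lambda})\,m_0^nh^{-1}o .$$
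Let $u=u_0e^{n\lambda}u'e^{-n\lambda}$, with $u'$ in a fixed compact identity neighbourhood of $U$. By (G3), these $u$ lie in a fixed compact set and have volume $c\beta_n$.

For each such $u$, the point $F_{x_0u}(n\lambda)=x_0u_0e^{n\lambda}u'o$ is boundedly close to $\gamma'g^no$. The points $F_{x_0u}(0)$ and $\gamma'o$ are boundedly close to $x_0o$. The first inequality of the lemma now follows from (F4) for the loop $ww_*^n$, together with (F1) and (F2). ∎

We also need **exponential multiple mixing**, due to Björklund–Einsiedler–Gorodnik [BEG, Theorem 1.1]. Its hypothesis of strong spectral gap holds because $\Gamma$ is irreducible and $G$ has no compact factors [KSa, Introduction].

For every $k\ge2$ there are $j,\kappa,C>0$ such that, for smooth functions $f_i$ on $Y$ and $a_i\in\mathfrak a$,
$$\Big|\int_Y\prod_{i=1}^kf_i(ye^{a_i})\,dy-\prod_{i=1}^k\int_Yf_i\Big|\le Ce^{-\kappa\min_{i\ne i'}|a_i-a_{i'}|}\prod_{i=1}^k\|f_i\|_{C^j}.\tag{4}$$

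The next lemma says that a flat containing $k$ special segments is still typical away from them. It is essential that $D_0$ does not depend on $k$.

**Lemma 9.** *There is $D_0$ such that for every $k\ge2$ there is $T_0$ with the following property. For each fixed $R$, as $n\to\infty$,*
$$\operatorname{vol}\{y\in Y:\ ye^a\in\mathcal B_n\cup\mathcal B_{2n},\ \ ye^{b_i}\in\mathcal S_R(\{w_*^n\})\text{ for }1\le i\le k\}=o(\beta_n^k),$$
*uniformly over $a,b_1,\dots,b_k\in\mathfrak a$ with $|a-b_i|\ge D_0n$ and $|b_i-b_{i'}|\ge T_0n$ for $i\ne i'$.*

*Proof.* Let $\mathcal W$ consist of paths of length at most $2n$, and let $R'\le n$. Membership of $\Gamma x$ in $\mathcal S_{R'}(\mathcal W)$ involves only points $F_x(z)$ with $|z|\le Cn$. For a suitable constant $A_0$, multiplying $x$ on the right by an element within $2e^{-A_0n}$ of the identity moves these points at most $1$. Convolution therefore gives a smooth function $f$ with
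$$1_{\mathcal S_{R'}(\mathcal W)}\le f\le1_{\mathcal S_{R'+1}(\mathcal W)},\qquad\|f\|_{C^j}\le C_je^{A_0jn}.$$
The constants $A_0,C_j$ do not depend on $\mathcal W$, $R'$ or $n$.

So there are smooth majorants $\phi$ of $1_{\mathcal S_R(\{w_*^n\})}$ and $\psi$ of $1_{\mathcal B_n\cup\mathcal B_{2n}}$ that satisfy such norm bounds, with $\int\phi=O(\beta_n)$ and $\int\psi=o(1)$. By (4) for two functions, there is $D_0$ such that
$$\int\phi(y)\psi(ye^z)\,dy=o(\beta_n)\qquad\text{whenever }|z|\ge D_0n.\tag{5}$$

Now fix $k$. We must bound $\int\psi(ye^a)\prod_i\phi(ye^{b_i})\,dy$. By (4) for $k+1$ functions, there is $D_k$ such that this integral is $o(\beta_n^k)$ whenever all mutual distances among $a,b_1,\dots,b_k$ are at least $D_kn$. Take $T_0\ge D_k$.

It remains to treat the case $|a-b_i|<D_kn$ for some $i$. Regard $\phi(y)\psi(ye^{a-b_i})$ as a single function of $y$. Its integral is $o(\beta_n)$ by (5). Its $C^j$ norm is at most $e^{C(j,k)n}$, with a constant independent of $T_0$. Apply (4) to the resulting $k$ functions at the points $b_1,\dots,b_k$. The main term is $o(\beta_n^k)$. So is the error term, once $T_0$ is large enough in terms of $k$. ∎

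## 6. Proof of the Theorem

### Choice of constants

Put $\delta=\lambda-\ell v$. Its component $\delta^\perp$ orthogonal to $v$ is nonzero. Choose $D$, and then an integer $k\ge2$, so that
$$D|\delta^\perp|\ge D_0+L+3,\qquad(D+k)|\delta|>L(D|\delta|+2)+3.\tag{6}$$

For a positive integer $T$, define
$$t_i=T+i(\ell+T),\qquad p_i=t_iv-(D+k-i)\delta\qquad(0\le i\le k),$$
and put $p_i'=p_i+\lambda$ for $0\le i<k$. Then $p_{i+1}=p_i'+Tv$. Each $p_i'$ is at distance at least $D_0+L+3$ from the line $\mathbb Rv$.

Fix $T$ so large that the points $p_i'$ are pairwise at least $T_0$ apart and
$$p_0-a\in\mathfrak a^+\qquad\text{whenever }|a|\le|v|+2.\tag{7}$$
This is possible because $v$ lies in the interior of $\mathfrak a^+$. Finally put $\eta=1/(2kLT)$.

We now let $n\to\infty$. Implied constants may depend on all these choices, but not on $n$.

### Step 1: many flats contain a steered line

We construct sets $\Omega_n\subset G$, contained in a fixed compact set and with $\operatorname{vol}\Omega_n\ge c\beta_n^k$, such that every $x\in\Omega_n$ has the following properties.

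**(i)** There is a set $B_1\subset\mathfrak a$ of volume at least $cn^r$ such that each $z_1\in B_1$ admits a $z_0$ with
$$|z_0|\le n,\qquad|z_1-z_0-nv|\le2\varepsilon_nn,\qquad d(\Phi_nF_x(z_1),F_x(z_0))=O(1).$$

**(ii)** For $0\le i<k$, we have $d(\Phi_{\ell n}F_x(np_i'),F_x(np_i))=O(1)$. Moreover, for some $\gamma_i\in\Gamma$, the points $\gamma_io$ and $\gamma_ig^no$ are within $O(1)$ of $F_x(np_i)$ and $F_x(np_i')$ respectively.

**(iii)** For $0\le i<k$, we have $d(\Phi_{Tn}F_x(np_{i+1}),F_x(np_i'))\le\eta Tn+O(1)$.

Lemma 7(a) gives a compact subset of $\mathcal O_1$, of volume at least $c$, on which (i) holds. We modify it $2k$ times by the following operation.

Let $\Omega\subset G$ be compact and let $b\in\mathfrak a^+$. Let $\mathcal E\subset G$ be a closed set with $\operatorname{vol}\{u\in U_0:x_0u\in\mathcal E\}\ge\beta$ for every $x_0\in G$. Put
$$\Omega'=\{x'\in\Omega\,e^bU_0e^{-b}:x'e^b\in\mathcal E\}.$$
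For each $u\in U_0$, this compact set contains a right translate of $\{x\in\Omega:xe^bu\in\mathcal E\}$. Averaging over $u$ gives
$$\operatorname{vol}\Omega'\ge\beta\operatorname{vol}\Omega/\operatorname{vol}U_0 .$$
If $x'=xe^bue^{-b}$, then (G3) shows that $x^{-1}x'$ is bounded and that
$$d(F_{x'}(a),F_x(a))=O(1)\qquad\text{for all }a\in b-\mathfrak a^+.\tag{8}$$

Perform this operation successively at $b=np_0,\,np_0',\,np_1,\dots,np_{k-1}'$.

- At $np_i$, let $\mathcal E$ be defined by the conclusion of Lemma 8. Here $\beta=c\beta_n$, and we obtain (ii) for the index $i$.
- At $np_i'$, let $\mathcal E$ be defined by the inequality in Lemma 7(b) with $m=Tn$. Here $\beta=c$, and we obtain (iii) for the index $i$.

By (7), and because $\lambda,v\in\mathfrak a^+$, all earlier properties involve only points of $b-\mathfrak a^+$. By (8) and (F1), they persist with larger $O(1)$ terms. The final set is $\Omega_n$.

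### Step 2: one of these flats is typical along the line $\mathbb Rv$

Let $\mathcal T_n\subset\mathfrak a$ be the $(L+3)n$-neighbourhood of the segment from $0$ to $t_knv$. Call $a\in\mathcal T_n$ *exceptional* for $x$ if $\Gamma xe^a\in\mathcal B_n\cup\mathcal B_{2n}$.

By (ii), there is a fixed $R$ such that $\Gamma xe^{np_i'}\in\mathcal S_R(\{w_*^n\})$ for all $x\in\Omega_n$ and all $i$. Every $a\in\mathcal T_n$ is at distance at least $D_0n$ from each $np_i'$. The projection $\Omega_n\to Y$ has bounded multiplicity.

Lemma 9 therefore shows that each $a\in\mathcal T_n$ is exceptional for only a proportion $o(1)$ of $\Omega_n$, uniformly in $a$. By Fubini's theorem, there is $x\in\Omega_n$ whose exceptional points have volume $o(n^r)$. Fix such an $x$ and write $F=F_x$.

### Step 3: this flat contains a line of velocity $v$

Call $z_0,\dots,z_j\in\mathfrak a$ a *chain* if $|z_0|\le n$ and, for $1\le i\le j$,
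$$|z_i-z_{i-1}-nv|\le2\varepsilon_nn,\qquad d(\Phi_nF(z_i),F(z_{i-1}))=O(1).$$
For $j\le t_k$ and large $n$, a chain satisfies
$$|z_i-inv|\le2n.\tag{9}$$

We show by induction that, for $1\le j\le t_k$, there is a set $B_j$ of endpoints $z_j$ of chains with $\operatorname{vol}B_j\ge c_jn^r$, where $c_j>0$ is independent of $n$. The case $j=1$ is (i).

Given $B_j$, apply Lemma 2 with $f=\Phi_n$. The resulting set $B_j^+$ has volume at least $cn^r$, and it lies in $\mathcal T_n$ by (9) and (F1). Let $B_{j+1}$ be its non-exceptional part. By Step 2, this retains at least half of the volume for large $n$.

Take $z_{j+1}\in B_{j+1}$. There is a chain $z_0,\dots,z_j$ with $d(\Phi_nF(z_{j+1}),F(z_j))=O(1)$. By (F1) and (F2), we also have $d(\Phi_{2n}F(z_{j+1}),F(z_{j-1}))=O(1)$. Applying (∗) with $m=n$ and with $m=2n$ gives, for some $\sigma\in W$,
$$|z_{j+1}-z_j-n\sigma v|\le2\varepsilon_nn,\qquad|z_{j+1}-z_{j-1}|=2n|v|+o(n).$$
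Hence $|\sigma v+v|=2|v|+o(1)$. Since $W$ is finite, this forces $\sigma v=v$ for large $n$. So $z_{j+1}$ extends the chain, and the induction is complete.

Fix a chain $z_0,\dots,z_{t_k}$.

### Step 4: the two lines do not fellow-travel

Properties (F1) and (F2) give the following estimate by telescoping. If $d(\Phi_{m_i}y_i,y_{i-1})\le E$ for $1\le i\le N$, then
$$d(\Phi_{m_1+\dots+m_N}y_N,y_0)\le NL(E+1).$$

Put $m=k(\ell+T)n=(t_k-t_0)n$. Apply the estimate first to the chain, and then to the $2k$ segments in (ii) and (iii). We obtain
$$d(\Phi_mF(z_{t_k}),F(z_{t_0}))=O(1),$$
$$d(\Phi_mF(np_k),F(np_0))\le2kL\eta Tn+O(1)=n+O(1).$$

The map $\Phi_m$ is $L$-Lipschitz and $F$ is isometric. Therefore
$$|np_0-z_{t_0}|\le L\,|np_k-z_{t_k}|+n+O(1).$$

On the other hand, (9) and the definition of $p_i$ give
$$|np_0-z_{t_0}|\ge\big((D+k)|\delta|-2\big)n,\qquad|np_k-z_{t_k}|\le\big(D|\delta|+2\big)n.$$
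Dividing by $n$ and letting $n\to\infty$ yields
$$(D+k)|\delta|\le L(D|\delta|+2)+3 .$$
This contradicts (6). Hence $\Gamma$ is not automatic. ∎

## References

- [Be] Y. Benoist, *Propriétés asymptotiques des groupes linéaires*, Geom. Funct. Anal. 7 (1997).
- [BEG] M. Björklund, M. Einsiedler, A. Gorodnik, *Quantitative multiple mixing*, J. Eur. Math. Soc. 22 (2020); arXiv:1701.00945.
- [BGV] C. Bonatti, X. Gómez-Mont, M. Viana, *Généricité d'exposants de Lyapunov non-nuls pour des produits déterministes de matrices*, Ann. Inst. H. Poincaré Anal. Non Linéaire 20 (2003).
- [BQ] Y. Benoist, J.-F. Quint, *Random Walks on Reductive Groups*, Springer, 2016.
- [E+] D. Epstein, J. Cannon, D. Holt, S. Levy, M. Paterson, W. Thurston, *Word Processing in Groups*, Jones and Bartlett, 1992.
- [FHT] B. Farb, G. C. Hruska, A. Thomas, *Problems on automorphism groups of nonpositively curved polyhedral complexes and their lattices*, arXiv:0803.2484.
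- [GS] S. Gersten, H. Short, *Rational subgroups of biautomatic groups*, Ann. of Math. 134 (1991).
- [Ha] M. F. Hagen, *Cocompactly cubulated crystallographic groups*, arXiv:1202.4462.
- [Hu] S. Hughes, *Lattices in a product of trees, hierarchically hyperbolic groups and virtual torsion-freeness*, Bull. Lond. Math. Soc. 54 (2022).
- [HV] S. Hughes, M. Valiunas, *Commensurating HNN-extensions: hierarchical hyperbolicity and biautomaticity*, arXiv:2203.11996.
- [IC] Problem session notes, ICERM, June 2021.
- [KSa] D. Kelmer, P. Sarnak, *Strong spectral gaps for compact quotients of products of PSL(2,ℝ)*, J. Eur. Math. Soc. 11 (2009); arXiv:0808.2368.
- [KSp] A. Katok, R. Spatzier, *First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity*, Publ. Math. IHÉS 79 (1994).
- [Le] F. Ledrappier, *Positivity of the exponent for stationary sequences of matrices*, in Lecture Notes in Math. 1186, Springer, 1986.
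- [LM] I. Leary, A. Minasyan, *Commensurating HNN extensions: nonpositive curvature and biautomaticity*, Geom. Topol. 25 (2021).
- [LY] E. Leuzinger, R. Young, *Filling functions of arithmetic groups*, Ann. of Math. 193 (2021).
- [Ma] G. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.
- [NS] W. Neumann, M. Shapiro, *Equivalent automatic structures and their boundaries*, Internat. J. Algebra Comput. 2 (1992).
- [Re] S. Rees, *The development of the theory of automatic groups*, arXiv:2205.14911.
- [Sw] J. Świątkowski, *Regular path systems and (bi)automatic groups*, Geom. Dedicata 118 (2006).
- [Zi] R. Zimmer, *Ergodic Theory and Semisimple Groups*, Birkhäuser, 1984.
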